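\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theorem*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\h}{\mathfrak{h}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Nielsen realisation for RAAGs with twists]{Nielsen realisation for right-angled Artin groups, with twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

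\begin{abstract}
Every finite extension of a right-angled Artin group $A_\Gamma$ acts properly and cocompactly on a CAT(0) piecewise Euclidean complex of the same dimension as the Salvetti complex. Hence a finite subgroup of $\Out(A_\Gamma)$ is realised on a compact non-positively curved complex exactly when it is induced by a group extension. This condition is automatic when $A_\Gamma$ has trivial centre, and can fail for $F_3\times\Z$. We also determine when the complex can be cubical; this is so for all finite groups of untwisted outer automorphisms.
\end{abstract}

\section{Introduction}

The right-angled Artin group (RAAG) $A_\Gamma$ of a finite simplicial graph $\Gamma$ is generated by the vertices of $\Gamma$, subject to the endpoints of each edge commuting. Edgeless graphs give free groups and complete graphs give free abelian groups, so the family of groups $\Out(A_\Gamma)$ contains both $\Out(F_n)$ and $\GL_n(\Z)$.

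At these two extremes, finite subgroups are geometric. By work of Culler \cite{Cul}, Khramtsov \cite{Khr} and Zimmermann \cite{Zim}, each finite subgroup of $\Out(F_n)$ comes from symmetries of a finite graph. Each finite subgroup of $\GL_n(\Z)$ comes from isometries of a flat torus, as one sees by averaging an inner product. Statements of this kind are known as \emph{Nielsen realisation}.

\smallskip
Hensel and Kielak \cite{HK} asked whether every finite $H<\Out(A_\Gamma)$ is induced by an isometric action on a compact non-positively curved space. They proved this when $H$ lies in the subgroup $\U^0(A_\Gamma)$, which involves neither twists nor graph symmetries, using a cube complex of the same dimension as the Salvetti complex. Bregman--Charney--Vogtmann \cite{BCV2} showed that such an $H$ even fixes a point of the outer space of $A_\Gamma$. Fioravanti \cite{Fio} allowed graph symmetries: for centreless $A_\Gamma$ he realised all finite subgroups of the untwisted group $\U(A_\Gamma)$ on cube complexes, with the dimension bound multiplied by $|H|$, and suggested that the optimal dimension should be attainable. All three results exclude twists.

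Twists bring two new phenomena. One is that cube complexes no longer suffice, as a rotation of order three of $\Z^2$ shows. The other is algebraic. Lifting an action to the universal cover produces an extension of $A_\Gamma$ by $H$, and when $A_\Gamma$ has centre such an extension need not exist. We prove that this is the only obstruction.

\begin{theorem*}
Let $\Gamma$ be a finite simplicial graph, let $H$ be a finite group, and let $\phi\colon H\to\Out(A_\Gamma)$ be a homomorphism.
\begin{enumerate}
\item The action $\phi$ is realised on a compact non-positively curved piecewise Euclidean complex if and only if it is induced by an extension $1\to A_\Gamma\to G\to H\to 1$. In particular, it is always realised when $A_\Gamma$ has trivial centre.
\item If $\phi(H)\leq\U(A_\Gamma)$, then $\phi$ is realised on a compact non-positively curved cube complex.
\end{enumerate}
In both cases the complex can be chosen to have the dimension of the Salvetti complex of $A_\Gamma$.
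\end{theorem*}

What we actually prove is that every finite extension of a RAAG is a CAT(0) group (Theorem~\ref{main}). Whether all virtually CAT(0) groups are CAT(0) is a long-standing question; see \cite{AHV}. We also characterise the actions which are realised on cube complexes (Corollary~\ref{cubical}), and exhibit an involution in $\Out(F_3\times\Z)$ which is not realised at all (Proposition~\ref{example}). We do not claim that our complexes are points of the outer space of \cite{BCV1}.

\subsection{Outline of the proof}
Let $G$ be a finite extension of $A_\Gamma$. The proof separates the directions in $A_\Gamma$ which behave like a free group from those which behave like a lattice.

The former are recorded by walls in a Cayley graph of $G$. The translates of the standard walls may cross far too often, so we replace them by walls of least norm (Sections~\ref{sec: cuts} and~\ref{sec: efficient}). The norm is the one introduced by Bergman \cite{Ber}, and the use of minimality to prevent crossing goes back to the theory of ends \cite{Ber,DD} and of least area surfaces \cite{FHS}; compare also \cite{NSSS}. The main new step, Proposition~\ref{crossing}, deals with minimal walls having different infinite stabilisers. It shows that they cross only in commuting directions. Sageev's construction then gives a cocompact $G$-cube complex $Y$ of the right dimension, in which the stabilisers in $A_\Gamma$ are abelian (Section~\ref{sec: part I}).

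These abelian stabilisers carry the twisting. We let their normalisers act on Euclidean spaces by averaging, and insert these spaces into $Y$ (Sections~\ref{sec: blow-up} and~\ref{sec: part II}). The insertion is in the spirit of the blow-up buildings of Huang--Kleiner \cite{HuK} and of Genevois' constructions for quasi-median graphs \cite{Gen}.

\section{Preliminaries}

\subsection{Graphs and RAAGs}
We fix a non-empty finite graph $\Gamma$ and write $A=A_\Gamma$. Subgraphs are always induced, and $A_\Delta$ is the subgroup generated by a subgraph $\Delta$. The link $\lk(\Delta)$ consists of the vertices adjacent to all of $\Delta$, so $\lk(\emptyset)=\Gamma$, and $\st(v)=\lk(v)\cup\{v\}$. The size $\dim\Gamma$ of a largest clique is the dimension of the Salvetti complex, and hence the largest rank of a free abelian subgroup of $A$.

A subgroup $P=xA_\Delta x^{-1}$ is \emph{parabolic}, of \emph{rank} $|\Delta|$. For any such $x$ we call $Px=xA_\Delta$ a \emph{standard coset} of $P$. We put $P^\perp=xA_{\lk(\Delta)}x^{-1}$, which is independent of $x$ by (1) below.

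\begin{prop}\label{parabolics}
Let $\Delta,\Sigma\subseteq\Gamma$ and $x\in A$.
\begin{enumerate}
\item We have $N_A(A_\Delta)=A_\Delta\times A_{\lk(\Delta)}$. If $x^{-1}A_\Delta x\leq A_\Sigma$, then $\Delta\subseteq\Sigma$ and $x\in N_A(A_\Delta)N_A(A_\Sigma)$.
\item We have $A_\Delta\cap xA_\Sigma x^{-1}=yA_\Theta y^{-1}$ for some $y\in A_\Delta$ and $\Theta\subseteq\Delta\cap\Sigma$.
\item If $x^n\in A_\Delta$ for some $n\neq0$, then $x\in A_\Delta$.
\end{enumerate}
\end{prop}
Part (1) is \cite[Proposition 2.2]{CCV} and part (2) is \cite[Proposition 3.4]{AM}. Part (3) holds because $A_\Delta$ is a retract and roots in $A$ are unique \cite{DK}.

It follows that if $Q\leq P$ are parabolic then $P^\perp\leq Q^\perp$, and either $Q=P$ or $Q$ has smaller rank and infinite index. Every subgroup lies in a least parabolic subgroup, its \emph{parabolic closure}.

\subsection{Words in RAAGs}
A \emph{letter} is a vertex or the inverse of one. Two reduced words represent the same element if and only if they differ by swapping neighbouring commuting letters \cite{Sv}. Thus, given $\Delta$, every $x\in A$ factors uniquely as
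\[x=\pi_\Delta(x)\,x'\]
where $\pi_\Delta(x)\in A_\Delta$ and no reduced word for $x'$ begins with a letter of $\Delta$. The map $\pi_\Delta$ is $A_\Delta$-equivariant.

\begin{lem}\label{gate}
Let $s$ be a letter. Either $\pi_\Delta(xs)=\pi_\Delta(x)$ and $(xs)'=x's$, or else $s$ is a letter of $\Delta$ adjacent to every vertex occurring in $x'$, and then $\pi_\Delta(xs)=\pi_\Delta(x)s$ and $(xs)'=x'$.
\end{lem}
\begin{proof}
A reduced word for $x's$ can begin with a letter of $\Delta$ only if this letter is the new $s$, swapped past all of $x'$.
\end{proof}

\subsection{Automorphisms of a RAAG}
By \cite{Lau,Sv}, the group $\Aut(A)$ is generated by
\begin{itemize}
\item inversions of vertices, and symmetries of $\Gamma$;
\item partial conjugations, which conjugate one component of $\Gamma\sm\st(y)$ by $y$;
\item transvections $w\mapsto wy$, where $w\neq y$ and $\lk(w)\subseteq\st(y)$.
\end{itemize}
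A transvection is a \emph{twist} if $w$ and $y$ are adjacent, and a \emph{fold} otherwise. The generators other than twists generate the subgroup $\U(A)\leq\Out(A)$ of \cite{CSV}. Omitting the symmetries as well gives $\U^0(A)$.

\subsection{Realisation and extensions}
A connected, complete, locally CAT(0) space is called non-positively curved, or NPC. Such a space \emph{realises} $\phi\colon H\to\Out(A)$ if its fundamental group is identified with $A$ and it carries an isometric $H$-action inducing $\phi$. Actions on complexes are required to permute the cells.

If $\phi$ is realised, then the pairs consisting of an element of $H$ and a lift of it to the universal cover form an extension of $A$ by $H$ inducing $\phi$. Such an extension exists if and only if the Eilenberg--Mac\,Lane obstruction, a class in $H^3(H;Z(A))$, vanishes \cite[Section IV.6]{Bro}.

\section{Stable subgraphs and blocks}

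The next condition is the familiar criterion for invariance of a subgraph; compare \cite{DW,BCV2}.

\begin{dfn}
A subgraph $\Delta$ is \emph{stable} if for every vertex $y\notin\Delta$
\begin{enumerate}
\item[(S1)] no $w\in\Delta$ satisfies $\lk(w)\subseteq\st(y)$, and
\item[(S2)] $\Delta$ meets at most one component of $\Gamma\sm\st(y)$.
\end{enumerate}
The conjugates of $A_\Delta$ are then called \emph{stable parabolics}. A stable parabolic $P$ is \emph{admissible} if $P^\perp\neq1$, that is if $N_A(P)\neq P$.
\end{dfn}

If $\Delta$ is stable, then every generator of $\Aut(A)$ other than a symmetry sends $A_\Delta$ to a conjugate of itself. Hence $\Aut(A)$ permutes the stable parabolics, and the admissible ones. A stable parabolic contained in an admissible one is admissible. Note that (S1) and (S2) hold at $y$ provided that
\begin{equation}\tag{$*$}
\text{some connected subgraph of $\Gamma\sm\st(y)$ contains a neighbour of each $w\in\Delta$.}
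\end{equation}

A vertex $v$ is \emph{dominant} (twist-dominant in \cite{BCV1}) if $\st(u)\subseteq\st(v)$ for some $u\neq v$. For any $v$ we have the cliques
\[[v]=\{w\mid \st(w)=\st(v)\}\ \subseteq\ Z(v)=\{w\mid\st(w)\supseteq\st(v)\}.\]
If $v$ is dominant, then so is every vertex of $Z(v)$. For a subgraph $C$, let $\partial C$ be the set of vertices outside $C$ with a neighbour in $C$.

\begin{lem}\label{examples}
\begin{enumerate}
\item If $u$ is not dominant, then $A_{\lk(u)}$ is admissible.
\item If $C$ is a component of $\Gamma\sm\st(v)$, then $A_{\partial C}$ is admissible.
\item If $v$ is dominant and $\lk(v)\subseteq\st(y)$, then $y\in Z(v)$. Moreover, $Z(v)$ is stable.
\item A stable parabolic which contains a vertex $u$ contains $A_{Z(u)}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) At $y\notin\st(u)$, the subgraph $\{u\}$ gives $(*)$. At $y=u$, condition (S2) is vacuous and (S1) says that $u$ is not dominant. Also $u\in A_{\lk(u)}^\perp$.

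(2) We have $\partial C\subseteq\lk(v)$, so $v\in A_{\partial C}^\perp$. At $y\notin\st(v)$ the subgraph $\{v\}$ gives $(*)$, and at $y\in\st(v)\sm\partial C$ the subgraph $C$ does.

(3) Take $u\neq v$ with $\st(u)\subseteq\st(v)$. Then $u\in\lk(v)\subseteq\st(y)$, so $y\in\st(u)\subseteq\st(v)$, and thus $\st(v)\subseteq\st(y)$. Applying this to each vertex of $Z(v)$ gives (S1), and (S2) holds for any clique.

(4) Let $u\in xA_\Delta x^{-1}$ with $\Delta$ stable. By Proposition~\ref{parabolics}(1) we have $u\in\Delta$, and we may take $x\in A_{\st(u)}$. Then $x$ centralises $Z(u)$, and $Z(u)\subseteq\Delta$ by (S1).
\end{proof}

\begin{dfn}
A \emph{block} is a conjugate of $A_{Z(v)}$ with $v$ dominant. For a block $U$, let $U^+$ be the subgroup generated by the blocks properly contained in $U$, and put $V_U=(U/U^+)\otimes\Q$.
\end{dfn}

By Lemma~\ref{examples}(3), the group $\Aut(A)$ permutes the blocks. If $U=A_{Z(v)}$, then $N_A(U)=A_{\st(v)}$ centralises $U$, and $V_U$ has basis $[v]$.

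\begin{dfn}
An action $\phi\colon H\to\Out(A)$ is \emph{monomial} if, for every block $U$, some basis of $V_U$ is permuted up to sign by all the automorphisms which preserve $U$ and represent elements of $\phi(H)$.
\end{dfn}

The following lemma will drive an induction on rank.

\begin{lem}\label{components}
Let $\Delta$ be stable, let $N\subseteq A$ be invariant under left multiplication by $A_\Delta$, and let $B$ be a component of $A\sm N$ in the standard Cayley graph of $A$. Then the stabiliser $S$ of $B$ in $A_\Delta$ is a stable parabolic.
\end{lem}
\begin{proof}
Write $\pi=\pi_\Delta$. After translating $B$, we may assume that $\pi(x_0)=1$ for some $x_0\in B$. Let $\Theta$ be the set of those $s\in\Delta$ which, for some $x\in B$, are adjacent to every vertex occurring in $x'$.

If $s$ and $x$ are related in this way and $x'\in B$, then $s\in S$, because $sx'=x's$ is a neighbour of $x'$ outside $N$. Using this and Lemma~\ref{gate}, induction along paths starting at $x_0$ shows that $\pi(x)\in S\cap A_\Theta$, and hence $x'\in B$, for all $x\in B$. Therefore $A_\Theta\leq S$. Conversely, each $p\in S$ satisfies $p=\pi(px_0)\in A_\Theta$. So $S=A_\Theta$.

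The subgraph $\Theta$ inherits (S1) and (S2) at vertices outside $\Delta$. Let $y\in\Delta\sm\Theta$. For $x\in B$ write $x'=\pi_{\lk(y)}(x')\,x''$, and note that $x''\neq1$ since $y\notin\Theta$. Let $I(x)$ be the non-empty clique of vertices with which a reduced word for $x''$ can begin. It is disjoint from $\lk(y)$. It does not contain $y$, as otherwise a reduced word for $x'$ would begin with $y^{\pm1}$.

If $x_1,x_2\in B$ are adjacent, then by Lemma~\ref{gate} one of $x_1''$ and $x_2''$ is a prefix of the other, so one of $I(x_1)$ and $I(x_2)$ contains the other. Thus $\bigcup_{x\in B}I(x)$ is a connected subgraph of $\Gamma\sm\st(y)$. Every vertex of $\Theta$ has a neighbour in it, so $(*)$ holds.
\end{proof}

\section{Cuts and ends}\label{sec: cuts}

From now on $G$ is a group containing $A$ as a normal subgroup of finite index. Fix a finite set $T\ni1$ of coset representatives, so that $G=AT$. Let $\mathcal C$ be the Cayley graph of $G$ for a finite generating set containing $T$ and the vertices of $\Gamma$. As $G$ is finitely presented, we may assume that $\mathcal C$ becomes simply connected when its triangles are filled in. A subset of $G$ is \emph{connected} if it spans a connected subgraph.

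In this section and the next, $P,P'$ and $Q$ are parabolic subgroups of $A$, acting on $\mathcal C$ from the left. A set of vertices or edges is \emph{$P$-finite} if it lies in finitely many $P$-orbits. A bounded neighbourhood of a $P$-finite set is $P$-finite. A set which is both $P$-finite and $P'$-finite is $(P\cap P')$-finite.

\begin{dfn}
For $W\subseteq G$, let $W^*=G\sm W$, and let $\delta W$ be the set of edges joining $W$ to $W^*$. A \emph{$P$-cut} is a $P$-invariant set $W$ such that $\delta W$ is $P$-finite. Two cuts $W$ and $W'$ \emph{cross} if the four \emph{corners} $W\cap W'$, $W\cap W'^*$, $W^*\cap W'$ and $W^*\cap W'^*$ are non-empty.
\end{dfn}

If $W\neq\emptyset,G$, then the stabiliser in $A$ of $\{W,W^*\}$ contains $P$ with finite index, and so equals $P$ by Proposition~\ref{parabolics}(3). We call $P$ the \emph{stabiliser} of $W$.

Suppose that $B\subseteq A$ is $P$-invariant and has $P$-finite coboundary in the standard Cayley graph of $A$. Then $BT$ is a $P$-cut, since $a^{-1}a'$ takes only finitely many values as $\{at,a't'\}$ runs over the edges of $\mathcal C$. If $B$ is connected in the Cayley graph of $A$, then $BT$ is connected.

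\subsection{Full ends}
A \emph{$P$-end} is an end of the locally finite graph $P\backslash\mathcal C$. Each $P$-end lies in exactly one side of each $P$-cut. The $P$-ends form a compact space, and the $P$-cuts give a basis of its topology.

\begin{dfn}
A $P$-end is \emph{full} if, for every $P$-finite $N\subseteq G$, it lies in a connected $P$-cut disjoint from $N$.
\end{dfn}

We stress that connectedness is required in $\mathcal C$, and not merely in the quotient. Note also that a non-empty $P$-cut contains a coset $Pg$.

\begin{lem}\label{non-full}
Let $P$ be stable, and let $\xi$ be a $P$-end which is not full. Then there are a stable parabolic $Q\lneq P$ and a $Q$-cut $K$ such that $\xi\in PK$ and $pK\cap K=\emptyset$ for all $p\in P\sm Q$.
\end{lem}
\begin{proof}
We may assume that $P=A_\Delta$. Choose a non-empty, $P$-invariant, $P$-finite set $N\subseteq A$ such that every connected $P$-cut containing $\xi$ meets $NT$. The components of $A\sm N$ fall into finitely many $P$-orbits. If $B$ is a component and $Q$ is its stabiliser in $P$, then $Q$ is a stable parabolic by Lemma~\ref{components}. The coboundary of $B$ is $Q$-finite, because it is $P$-finite and distinct translates of $B$ have disjoint coboundaries. So $K=BT$ is a connected $Q$-cut disjoint from $NT$.

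The finitely many $P$-cuts $PK$ cover $G\sm NT$, so one of them contains $\xi$. For this one $Q\neq P$, by the choice of $N$.
\end{proof}

\subsection{Splitting}
The next notion is essentially the strong crossing of Scott--Swarup \cite{SS}.

\begin{dfn}
Let $W'$ be a $P'$-cut. We say that $P$ \emph{avoids} $W'$ if $P\cap W'$ is $(P\cap P')$-finite. We say that $W'$ \emph{splits} $P$ if $P$ avoids neither $W'$ nor $W'^*$.
\end{dfn}

\begin{lem}\label{splitting}
Let $W$ be a $P$-cut, let $W'$ be a $P'$-cut, and put $Q=P\cap P'$.
\begin{enumerate}
\item If some coset $Pg$ meets $W'$ in a $Q$-finite set, then so does every $P$-finite set.
\item If $P$ avoids $W'$ and $P'$ avoids $W$, then $W\cap W'$ is a $Q$-cut.
\item If $W'$ splits $P$, then $P^\perp\leq P'$.
\item If $W'$ splits $P$, and both $W$ and $W^*$ contain full $P$-ends, then $W$ splits $P'$.
\item If $P'\lneq P$ and $P$ avoids $W'$, then the $P$-cut $PW'$ contains no full $P$-end.
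\end{enumerate}
\end{lem}
\begin{proof}
(1) Fix $h\in G$. The elements $p\in P$ for which $W'$ separates $pg$ from $ph$ lie at bounded distance from $\delta W'$, so they form a $Q$-finite set.

(2) Each edge of $\delta(W\cap W')$ either belongs to $\delta W$ and has an endpoint in $W'$, or belongs to $\delta W'$ and has an endpoint in $W$. Both families are $Q$-finite by (1).

(3) Suppose that $z\in P^\perp\sm P'$. We claim that for any finite $F\subseteq G$, only finitely many of the cosets $Pz^n$ meet $P'F$. Otherwise two of them meet the same coset $P'f$, and so $pz^k\in P'$ for some $p\in P$ and $k\neq0$. By Proposition~\ref{parabolics}(2), the group $P'\cap(P\times P^\perp)$ is the product of its intersections with the two factors. Hence $z^k\in P'$, and so $z\in P'$, a contradiction.

Thus the distance from $Pz^n=z^nP$ to $\delta W'$ tends to infinity. As $P$ is finitely generated, any two points of $z^nP$ are joined by a chain in $z^nP$ with steps of length bounded independently of $n$. So for large $n$ this coset lies in one side of $W'$, and by (1) the cut $W'$ does not split $P$.

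(4) Suppose that $W$ does not split $P'$; say $P'$ avoids $W$. By (1), the edges of $\delta W'$ with an endpoint in $W$ form a $Q$-finite set. A full end in $W$ lies in a connected $P$-cut $B$ which touches neither these edges nor $\delta W$. Then $B\subseteq W$, and $B$ lies in one side of $W'$. Since $B$ contains a coset $Pg$, the cut $W'$ does not split $P$.

(5) A full end lies in a connected $P$-cut $B$ which does not touch $\delta W'$. It contains a coset $Pg$. This coset is not $P'$-finite, so by (1) it is not contained in $W'$. Hence $B$ is disjoint from $W'$, and therefore from $PW'$.
\end{proof}

\subsection{Connected cuts}
We recall a finiteness argument from the theory of tracks \cite{Dun}. Call two edges \emph{neighbours} if they lie in a common triangle of $\mathcal C$.

\begin{lem}\label{tracks}
Let $W$ be a $P$-cut such that $W$ and $W^*$ are non-empty and connected. Then any two edges of $\delta W$ are joined by a chain of neighbours in $\delta W$. For each $n$, there are only finitely many $G$-orbits of such cuts with $|P\backslash\delta W|\leq n$, where $P$ is allowed to vary.
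\end{lem}
\begin{proof}
A triangle contains zero or two edges of $\delta W$. So each class of edges joined by chains is a cocycle modulo $2$, and hence equals $\delta W_1$ for some $W_1\subseteq G$. As $W$ and $W^*$ are connected, $W_1$ is one of them. This proves the first statement.

Now $P$ acts freely on the vertices of the connected graph formed by $\delta W$ and the neighbour relation. Choose a connected set $F$ of orbit representatives. Then $P$ is generated by the elements $p$ such that $pF$ contains a neighbour of an edge of $F$. Translate so that some edge of $F$ contains $1$. Then $F$ and these generators lie in a ball whose radius depends only on $n$. They determine $\delta W=PF$, and so $\{W,W^*\}$.
\end{proof}

\section{Efficient cuts}\label{sec: efficient}

For $P$-invariant sets $S,S'\subseteq G$, let $\langle S,S'\rangle_P$ be the sequence whose $r$-th term, $r\geq1$, is the number of $P$-orbits of pairs $(x,y)\in S\times S'$ with $d(x,y)\leq r$. The terms are finite whenever a $P$-cut separates $S$ from $S'$. We order integer sequences lexicographically, which makes them a totally ordered abelian group. Following Bergman \cite{Ber}, the \emph{norm} of a $P$-cut is
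\[\|W\|=\langle W,W^*\rangle_P.\]

\begin{dfn}
Let $P$ be admissible. A $P$-cut $W$ is \emph{efficient} if there are full $P$-ends $\xi\in W$ and $\eta\in W^*$, called \emph{terminals}, such that $W$ has least norm among the $P$-cuts separating them.
\end{dfn}

The set of efficient cuts is closed under complements. It is also $G$-invariant, since $gW$ is a $gPg^{-1}$-cut and conjugation by $g\in G$ is an automorphism of $A$.

\begin{lem}\label{existence}
Let $P$ be admissible. Any two distinct full $P$-ends are the terminals of an efficient cut. Both sides of an efficient cut are connected.
\end{lem}
\begin{proof}
Consider the $P$-cuts $W$ separating the two ends for which the first term $|P\backslash\delta W|$ of the norm is least. The graph $P\backslash W$ is connected, since otherwise its component containing the relevant end would have smaller coboundary. By fullness $W$ contains a non-empty connected $P$-invariant set, so $W$ is itself connected. The same applies to $W^*$. By Lemma~\ref{tracks} these cuts have only finitely many different norms, so there is a least one.
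\end{proof}

An efficient cut is minimal among $P$-invariant competitors. We need to know that it also cannot be improved by modifications invariant under a smaller group.

\begin{lem}\label{cover}
Let $W$ be an efficient $P$-cut with terminal $\xi\in W$. Let $Q\leq P$, and let $K\subseteq W$ be a $Q$-cut such that $P$ avoids $K$ and $\xi\notin PK$. Then
\[\langle K,W\sm K\rangle_Q\geq\langle K,W^*\rangle_Q.\]
\end{lem}
\begin{proof}
For $x\in G$, let $m(x)$ be the number of cosets $Qp\subseteq P$ with $px\in K$. It is finite by Lemma~\ref{splitting}(1). The function $m$ is $P$-invariant and changes only across edges in $P\delta K$. So it takes finitely many values, and the sets $M_j=\{x\mid m(x)\geq j\}$, $j\geq1$, are $P$-cuts contained in $PK\subseteq W$. The cut $W\sm M_j$ still separates the terminals. Since
\[\|W\sm M_j\|=\|W\|+\langle M_j,W\sm M_j\rangle_P-\langle M_j,W^*\rangle_P,\]
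efficiency gives $\langle M_j,W\sm M_j\rangle_P\geq\langle M_j,W^*\rangle_P$. We sum this over $j$.

On the right, the $P$-orbit of a pair $(x,y)\in W\times W^*$ is counted $m(x)$ times, so the sum is $\langle K,W^*\rangle_Q$. On the left, the orbit of $(x,y)\in W\times W$ is counted $\max\{m(x)-m(y),0\}$ times. This is at most the number of cosets $Qp$ with $px\in K$ and $py\notin K$. So the sum on the left is termwise at most $\langle K,W\sm K\rangle_Q$.
\end{proof}

\begin{prop}\label{crossing}
Let $W$ and $W'$ be efficient cuts with stabilisers $P$ and $P'$. If they cross, then $W'$ splits $P$ and $W$ splits $P'$. In particular, $P^\perp\leq P'$ and $P'^\perp\leq P$.
\end{prop}
\begin{proof}
The last statement follows from the first by Lemma~\ref{splitting}(3). By Lemma~\ref{splitting}(4), the two splitting conditions are equivalent. Suppose that both fail, and put $Q=P\cap P'$.

We claim that, after replacing $W$ or $W'$ by its complement and possibly changing terminals, the following holds for $K=W\cap W'$:
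\begin{itemize}
\item $P$ avoids $W'$ and $P'$ avoids $W$, so $K$ is a $Q$-cut avoided by $P$ and $P'$;
\item the terminals $\xi\in W$ and $\xi'\in W'$ satisfy $\xi\notin PK$ and $\xi'\notin P'K$.
\end{itemize}

\noindent\emph{Case 1: $Q\neq P$ and $Q\neq P'$.} Choose the sides so that the first condition holds. The second follows from Lemma~\ref{splitting}(5).

\smallskip\noindent\emph{Case 2: $Q=P\neq P'$, or symmetrically.} Choose the side $W$ so that $P'$ avoids it. The group $P=Q$ avoids both sides of $W'$, so $W\cap W'$ and $W\cap W'^*$ are $P$-cuts partitioning $W$. Choose the side $W'$ so that $\xi\notin W\cap W'$. Again $\xi'\notin P'K$ by Lemma~\ref{splitting}(5).

\smallskip\noindent\emph{Case 3: $P=P'$.} It is enough to find a corner containing no terminal. If there is none, then each corner contains exactly one of the four terminals. The terminals of $W$ then lie in opposite corners, since otherwise $W'$ would not separate its own terminals; likewise for those of $W'$. So each cut separates both pairs, and $\|W\|=\|W'\|$. We may thus use the terminals of $W$ for $W'$ as well, which frees two corners.

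\smallskip
This proves the claim. Put $K_1=W\sm W'$, $K_2=W'\sm W$ and $K_0=W^*\cap W'^*$. Applying Lemma~\ref{cover} to $W$ and to $W'$ gives
\[\langle K,K_1\rangle_Q\geq\langle K,K_2\rangle_Q+\langle K,K_0\rangle_Q,\qquad
\langle K,K_2\rangle_Q\geq\langle K,K_1\rangle_Q+\langle K,K_0\rangle_Q.\]
Adding these, we get $\langle K,K_0\rangle_Q=0$. So $K$ or $K_0$ is empty, and the cuts do not cross.
\end{proof}

Finally, we show that there are enough efficient cuts.

\begin{prop}\label{enough}
Let $P$ be admissible and let $W_0$ be a $P$-cut. There are a $P$-finite set $N$ and a finite set $\mathcal F$ of efficient cuts, with stabilisers contained in $P$, such that any $x\in W_0\sm N$ and $y\in W_0^*\sm N$ are separated by a $P$-translate of a member of $\mathcal F$.
\end{prop}
\begin{proof}
We induct on the rank of $P$. Call a pair $(O,O')$ of $P$-cuts \emph{good} if the conclusion holds, for some $N$ and $\mathcal F$, with $O$ and $O'$ in place of $W_0$ and $W_0^*$. Given $P$-ends $\xi\in W_0$ and $\eta\in W_0^*$, we first find a good pair with $\xi\in O$ and $\eta\in O'$.

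If both ends are full, take the two sides of an efficient cut separating them. Otherwise, by symmetry, $\xi$ is not full. Let $Q$ and $K$ be given by Lemma~\ref{non-full}. Since $P\cap K$ is at most one $Q$-orbit, $K_0=K\cap W_0$ is a $Q$-cut by Lemma~\ref{splitting}(2). The group $Q$ is admissible of smaller rank, so induction gives $N$ and $\mathcal F$ for $K_0$. As $W_0^*$ is disjoint from every $P$-translate of $K_0$, the pair $(PK_0,W_0^*)$ is good, with $PN$ and $\mathcal F$. Moreover $\xi\in PK\cap W_0=PK_0$.

By compactness, finitely many good pairs cover all the pairs $(\xi,\eta)$. They then cover all $(x,y)\in W_0\times W_0^*$ with $x$ and $y$ outside some $P$-finite set, for otherwise a sequence of uncovered pairs would subconverge to an uncovered pair of ends. Taking unions finishes the proof.
\end{proof}

\section{Blowing up cube complexes}\label{sec: blow-up}

In this section $Y$ is a finite-dimensional CAT(0) cube complex. A hyperplane is \emph{adjacent} to a convex subcomplex $Y_0$ if it is dual to an edge with exactly one endpoint in $Y_0$.

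\begin{lem}\label{complement}
Let $Y_0$ be a non-empty convex subcomplex and let $D$ be a component of $Y\sm Y_0$. The hyperplanes adjacent to $Y_0$ and contained in $D$ form a non-empty set, which is connected under the relation of crossing. Moreover, $D\cup Y_0$ is a convex subcomplex.
\end{lem}
\begin{proof}
For an adjacent hyperplane $\h$, let $\h^-$ be the convex subcomplex spanned by the vertices on the same side of $\h$ as $Y_0$. Then $Y_0=\bigcap\h^-$, so $Y\sm Y_0$ is the union of the connected open sets $Y\sm\h^-$. If two of these sets meet, they share a vertex. The other three quadrants of the two hyperplanes contain, respectively, $Y_0$ and the outer endpoints of the two dual edges. So the hyperplanes cross. This proves the first statement. The set $D\cup Y_0$ is the intersection of the $\h^-$ with $\h\not\subseteq D$.
\end{proof}

Suppose that for each $U$ in some index set $\mathcal U$ we are given
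\begin{itemize}
\item a non-empty convex subcomplex $Y_U\subseteq Y$;
\item a Euclidean space $E_U$, decomposed into convex polytopes;
\item a locally constant map $\rho_U$ from $Y\sm Y_U$ to the vertex set of $E_U$.
\end{itemize}
Assume that each vertex of $Y$ lies in boundedly many $Y_U$, and that only finitely many isometry types of polytopes occur. The \emph{blow-up} of $Y$ is
\[X=\Big\{\big(y,(x_U)\big)\in Y\times\prod_{U\in\mathcal U}E_U\ \Big|\ x_U=\rho_U(y)\text{ whenever }y\notin Y_U\Big\}.\]
For a cube $c$ of $Y$, put $E_c=\prod_{Y_U\supseteq c}E_U$. The remaining coordinates are constant over the interior of $c$, so $X$ is a union of copies of the spaces $c\times E_c$. Their product cells make $X$ a piecewise Euclidean complex with finitely many shapes. We give it the path metric.

\begin{prop}\label{blow-up}
The blow-up $X$ is CAT(0).
\end{prop}
\begin{proof}
For a convex subcomplex $Y'\subseteq Y$ and $\mathcal V\subseteq\mathcal U$, let $X(Y',\mathcal V)$ be defined in the same way, with $y\in Y'$ and with only the coordinates in $\mathcal V$.

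We first show that if $Y''\subseteq Y'$ is a non-empty convex subcomplex, then $X(Y'',\mathcal V)$ is isometrically embedded in $X(Y',\mathcal V)$. The gate projection $g\colon Y'\to Y''$ sends each convex subcomplex meeting $Y''$ into itself. Define a map by replacing $y$ with $g(y)$, keeping $x_U$ if $Y_U$ meets $Y''$, and otherwise replacing $x_U$ with the constant value of $\rho_U$ on $Y''$. If $Y_U$ meets $Y''$, then $g$ preserves the intersections of $Y'$ with $Y_U$ and with each $D\cup Y_U$, by Lemma~\ref{complement}. So the map does land in $X(Y'',\mathcal V)$. It is a retraction, and it is a coordinate projection on each cell. Hence it is $1$-Lipschitz, which proves the assertion.

Next we show, by induction on the size of a finite set $\mathcal V$, that $X(Y',\mathcal V)$ is CAT(0) for all finite convex $Y'$. This is clear when $\mathcal V=\emptyset$. Adding an index $U$ changes nothing if $Y'\cap Y_U=\emptyset$. Otherwise put $X_0=X(Y'\cap Y_U,\mathcal V)$. Then $X(Y',\mathcal V\cup\{U\})$ is obtained from $X_0\times E_U$ by attaching the space $X(Y'\cap(D\cup Y_U),\mathcal V)$ along $X_0\times\{\rho_U(D)\}$, for each of the finitely many components $D$ of $Y\sm Y_U$ meeting $Y'$. These are gluings of CAT(0) spaces along complete convex subspaces, so the result is CAT(0) \cite[Theorem II.11.1]{BH}.

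Any finite subset of $X$ lies over a finite convex subcomplex $Y'$, which meets only finitely many $Y_U$. So it lies in an isometrically embedded CAT(0) subspace. The proposition follows, since the CAT(0) inequality can be tested on quadruples of points.
\end{proof}

\section{Proof of the main theorem: preliminaries}

The following is the group-theoretic form of the main theorem. It is proved in the next two sections.

\begin{thm}\label{main}
Let $G$ contain $A=A_\Gamma$ as a normal subgroup of finite index. Then $G$ acts properly and cocompactly, by cellular isometries, on a CAT(0) piecewise Euclidean complex $X$ of dimension $\dim\Gamma$. If $G/A\to\Out(A)$ is monomial, then $X$ can be taken to be a cube complex.
\end{thm}

\begin{proof}[Deduction of the theorem in the introduction]
(1) We have seen that an extension is necessary, and that it exists when $Z(A)=1$. Given an extension $G$, the torsion-free group $A$ acts freely on $X$, and the action of $H=G/A$ on $A\backslash X$ realises $\phi$.

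(2) Write $A=\Z^k\times A'$, where $\Z^k$ is generated by the vertices adjacent to all others, and the centreless group $A'$ is generated by the remaining vertices. Every generator of $\Aut(A)$ other than a twist preserves both factors. So $\phi$ gives actions $H\to\GL_k(\Z)$ and $H\to\Out(A')$. The latter is induced by an extension $G'$, and then $\Z^k\rtimes G'$ induces $\phi$.

By Lemma~\ref{examples}(3), no fold moves a dominant vertex. Hence untwisted automorphisms permute the conjugates of the dominant vertices and of their inverses. Those which preserve $U=A_{Z(v)}$ therefore permute the basis $[v]$ of $V_U$ up to sign. So $\phi$ is monomial.
\end{proof}

\begin{cor}\label{cubical}
Let $H$ be finite. An action $\phi\colon H\to\Out(A)$ is realised on a compact NPC cube complex if and only if it is monomial and induced by an extension. In this case the complex can be taken to have dimension $\dim\Gamma$.
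\end{cor}
\begin{proof}
Combine Theorem~\ref{main} with Proposition~\ref{converse} below.
\end{proof}

For instance, if distinct vertices of $\Gamma$ have distinct stars, then every $V_U$ is one-dimensional and every action is monomial. All finite extensions of $A$ are then cocompactly cubulated, even when they involve twists.

\section{Proof of the main theorem: part I}\label{sec: part I}

In this section we build a $G$-cube complex $Y$ in which the stabilisers in $A$ are generated by blocks.

\subsection{Constructing the cube complex}
We use the following finitely many \emph{standard splittings} of $A$:
\begin{itemize}
\item for each non-dominant vertex $u$, the HNN extension of $A_{\Gamma\sm\{u\}}$ over $A_{\lk(u)}$;
\item for each dominant vertex $v$ and each component $C$ of $\Gamma\sm\st(v)$, the amalgam of $A_{\Gamma\sm C}$ and $A_{C\cup\partial C}$ over $A_{\partial C}$.
\end{itemize}
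Let $\mathcal T$ be the Bass--Serre tree of one of these. Fix a vertex $o$ and an edge $e$, whose stabiliser $P$ is admissible by Lemma~\ref{examples}. Define a Lipschitz map $f\colon G\to\mathcal T$ by $f(at)=a.o$ for $a\in A$ and $t\in T$. The preimage $W_0$ of one side of $e$ is a $P$-cut, and we apply Proposition~\ref{enough} to it.

Let $\mathcal W$ consist of the \emph{walls} $\{W,W^*\}$, where $W$ runs over the $G$-translates of the finitely many efficient cuts obtained in this way from all the standard splittings. Each edge of $\mathcal C$ lies in the coboundary of only finitely many of these walls.

Let $Y$ be the dual CAT(0) cube complex \cite{Sag,HrW}, on which $G$ acts. Its hyperplanes correspond to the walls, and cross exactly when the walls do. The elements of $G$ determine vertices of $Y$ equivariantly, and the combinatorial distance between two of them is the number of walls separating them.

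\begin{claim}\label{dimension}
Let $P_1,\dots,P_k$ be the stabilisers of pairwise crossing walls, and let $B\leq\bigcap P_i$ be free abelian. Then $k+\operatorname{rank}B\leq\dim\Gamma$. In particular, $Y$ is finite-dimensional.
\end{claim}
\begin{proof}
Pick a non-trivial $z_i\in P_i^\perp$ for each $i$. By Proposition~\ref{crossing}, the group $P_i$ contains $B$ and every $z_j$ with $j\neq i$. Since $z_i$ centralises $P_i$ and $\langle z_i\rangle\cap P_i=1$, the $z_i$ and $B$ generate $\Z^k\times B$.
\end{proof}

\begin{claim}\label{cocompact}
There are finitely many $A$-orbits of cubes in $Y$.
\end{claim}
\begin{proof}
Suppose that $W$ and $W'$ cross. Both sides of $W'$ are connected, so each contains an edge of $\delta W$. By Lemma~\ref{tracks}, the set $\delta W$ comes within distance $1$ of $\delta W'$.

As there are finitely many $A$-orbits of walls, each coboundary is at uniformly bounded Hausdorff distance from a standard coset. Standard cosets span convex subcomplexes of the universal cover of the Salvetti complex. A bounded neighbourhood of such a subcomplex lies in a convex subcomplex contained in a larger bounded neighbourhood \cite[Lemma 13.15]{HW}, and finitely many pairwise intersecting convex subcomplexes have a common vertex. Hence the coboundaries of any family of pairwise crossing walls all meet a ball of uniform radius. So there are finitely many $A$-orbits of such families. Finally, a maximal cube is determined by the hyperplanes crossing it.
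\end{proof}

\subsection{Identifying the stabilisers}
If $a\in A$ permutes a finite set of walls, then by Proposition~\ref{parabolics}(3) it lies in the stabiliser of each, and preserves both sides. This has two consequences.
\begin{itemize}
\item An element of $A$ which preserves a cube fixes it pointwise. So the fixed-point set of a subgroup of $A$ is a convex subcomplex.
\item If a subgroup of $A$ fixes a vertex $y$, then it fixes a vertex $y'$ if and only if it lies in the stabiliser of every wall separating $y$ from $y'$.
\end{itemize}

\begin{claim}\label{hyperbolic}
If $a\in A$ is hyperbolic in a standard splitting, then its orbits in $Y$ are unbounded.
\end{claim}
\begin{proof}
After conjugating, the axis of $a$ contains $e$. Let $N$ and $\mathcal F$ be the sets associated with $W_0$. Let $N'$ be the union of $N$ and the endpoints of the edges in $P\delta W$, for $W\in\mathcal F$. This set is $P$-finite, so $f(N')$ is bounded. Thus for some $k$ the sets $a^{ki}N'$, $i\in\Z$, are pairwise disjoint.

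For fixed $i$ and large $n$, the elements $a^{n-ki}$ and $a^{-n-ki}$ lie outside $N$ and on opposite sides of $W_0$. So $a^n$ and $a^{-n}$ are separated by a wall whose coboundary lies in $a^{ki}N'$. Different values of $i$ give different walls.
\end{proof}

\begin{claim}\label{elliptic}
If $\Sigma$ is a clique of dominant vertices, then $A_\Sigma$ fixes a vertex of $Y$.
\end{claim}
\begin{proof}
Let $v\in\Sigma$, and take $u\neq v$ with $\st(u)\subseteq\st(v)$. Let $W$ be one of the finitely many walls separating $1$ from $v$. Its stabiliser $P$ does not contain $v$, and so does not contain $u$, by Lemma~\ref{examples}(4). Hence the parabolic subgroup $P\cap\langle u,v\rangle$ is trivial, and $\delta W$ meets the grid $\langle u,v\rangle\cong\Z^2$ in a finite set. Therefore all but finitely many powers of $v$ lie on the same side of $W$.

It follows that the number of translates $v^iW$ separating $1$ from $v^n$ is bounded independently of $n$. Every wall separating $1$ from $v^n$ is such a translate, for one of the finitely many $W$. So $v$ has bounded orbits, and hence so does the abelian group $A_\Sigma$. It thus fixes a point, and so a vertex.
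\end{proof}

\begin{claim}\label{stabilisers}
The stabiliser $A_c$ of a cube $c$ is conjugate to $A_\Sigma$, where $\Sigma$ is a possibly empty clique of dominant vertices such that $Z(v)\subseteq\Sigma$ for all $v\in\Sigma$.
\end{claim}
\begin{proof}
After conjugating, the parabolic closure of $A_c$ is some $A_\Theta$. Since the rank is bounded, $A_\Theta$ is also the parabolic closure of a finitely generated subgroup $B\leq A_c$. By Claim~\ref{hyperbolic}, all elements of $B$ are elliptic in each standard splitting, so $B$ fixes a vertex of each tree \cite[Section I.6.5]{Ser}. The vertex stabilisers are parabolic, so $A_\Theta$ fixes these vertices too.

By Proposition~\ref{parabolics}(1), the subgraph $\Theta$ therefore contains only dominant vertices. Moreover, if $v\in\Theta$ and $C$ is a component of $\Gamma\sm\st(v)$, then $\Theta\cap C=\emptyset$, because $v\notin C\cup\partial C$. So $\Theta$ is a clique, and hence so is $\Sigma=\bigcup_{v\in\Theta}Z(v)$.

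By Claim~\ref{elliptic}, the group $A_\Sigma$ fixes a vertex $y$. The stabiliser of a wall separating $y$ from a vertex of $c$ contains $A_c$. So it contains $A_\Theta$, and then $A_\Sigma$ by Lemma~\ref{examples}(4). Thus $A_\Sigma$ fixes $c$, and $A_c=A_\Sigma$.
\end{proof}

\section{Proof of the main theorem: part II}\label{sec: part II}

Let $\mathcal U$ be the set of blocks, on which $G$ acts by conjugation. For $U\in\mathcal U$, let $Y_U\subseteq Y$ be the fixed-point set of $U$. It is a non-empty convex subcomplex by Claim~\ref{elliptic}. By Claim~\ref{stabilisers}, each vertex lies in at most $\dim\Gamma$ of these subcomplexes. We now construct the remaining data for a blow-up.

\subsection{Constructing the flats}
Fix $U=A_{Z(v)}$, and put $G_U=N_G(U)$ and
\[R=A\cap G_U=A_{\st(v)}=A_{[v]}\times M,\qquad\text{where } M=A_{\st(v)\sm[v]}.\]
Note that $v\in M^\perp$. The group $G_U$ acts on $V_U$ through the finite group $G_U/R$. Consider the following conditions on a homomorphism $\chi\colon R\to V_U$.
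\begin{enumerate}
\item[(a)] The restriction of $\chi$ to $U$ is the natural map.
\item[(b)] If $P$ is a stable parabolic not containing $U$, then $\chi(P\cap R)=0$.
\item[(c)] For every component $D$ of $Y\sm Y_U$, the map $\chi$ vanishes on the stabiliser of $D$ in $R$.
\end{enumerate}

\begin{claim}\label{chi}
The projection $\chi_0\colon R\to A_{[v]}\subseteq V_U$ satisfies (a), (b) and (c).
\end{claim}
\begin{proof}
Condition (a) is clear. In (b), we have $P\cap R=rA_\Theta r^{-1}$ with $r\in R$. The vertices of $[v]$ are central in $R$, and none of them lies in $P$, by Lemma~\ref{examples}(4). So $\Theta\cap[v]=\emptyset$, and (b) follows.

For (c), define $\psi\colon G\to V_U$ by $\psi(at)=\chi_0(\pi_{\st(v)}(a))$ for $a\in A$ and $t\in T$. Then $\psi(rx)=\chi_0(r)+\psi(x)$ for $r\in R$. Suppose that $\psi(as)\neq\psi(a)$ for some $a\in A$ and some letter $s$. By Lemma~\ref{gate}, the letter $s$ belongs to $[v]$ and $a\in R$; in particular $asa^{-1}=s$. This has two consequences.
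\begin{itemize}
\item Every level set of $\psi$ is an $M$-cut.
\item If $P$ is a stable parabolic not containing $U$, then $\psi$ is constant on each standard coset of $P$. Indeed, an edge $\{a,as\}$ of such a coset has $asa^{-1}\in P$.
\end{itemize}
The stabiliser of a hyperplane adjacent to $Y_U$ does not contain $U$, since otherwise $U$ would fix both endpoints of the dual edge. Hence it does not contain $v$.

Let $W$ and $W'$ give crossing hyperplanes adjacent to $Y_U$, with stabilisers $P$ and $P'$. We show that $\psi$ takes the same value on any standard cosets $Pa$ and $P'b$. Suppose not, and let $L$ be the level set containing $P'b$. We use the parts of Lemma~\ref{splitting}.

Since $Pa\cap L=\emptyset$, the group $P$ avoids $L$ by (1). Since $v\in M^\perp\sm P$, by (3) we may choose the side $W$ so that $M$ avoids it. By (2), the set $K=W\cap L$ is an $(M\cap P)$-cut. Now $v\in(M\cap P)^\perp\sm P'$, so by (3) the cut $W'$ does not split $M\cap P$. By (4), the cut $K$ does not split $P'$. But $K$ and $W$ have the same intersection with $P'b\subseteq L$. So $W$ does not split $P'$, by (1). This contradicts Proposition~\ref{crossing}.

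Now let $r\in R$ preserve $D$. It permutes the hyperplanes in $D$ adjacent to $Y_U$. If there is only one, then $r$ lies in its stabiliser, and $\chi_0(r)=0$ by (b). If there are several, then by Lemma~\ref{complement} and the above, $\psi$ takes a single value on all the standard cosets of all their stabilisers. The element $r$ permutes these cosets and adds $\chi_0(r)$ to the value. So $\chi_0(r)=0$.
\end{proof}

The finite group $G_U/R$ acts on homomorphisms by $(g.\chi)(r)=g.\chi(g^{-1}rg)$. The set of those satisfying (a), (b) and (c) is convex and invariant. Averaging $\chi_0$, we get an invariant homomorphism $\chi_U$ in this set. Since $H^2(G_U/R;V_U)=0$, the inflation--restriction sequence shows that $\chi_U$ extends to a $1$-cocycle on $G_U$. Thus $G_U$ acts affinely on $V_U$, with the given linear part, and each $r\in R$ translates by $\chi_U(r)$.

Choose a lattice $\Lambda_0\subset V_U$ and an inner product, both invariant under $G_U/R$. In the monomial case, take $\Lambda_0$ to be spanned by an orthonormal basis which is permuted up to sign. As $G_U$ is finitely generated, the cocycle takes values in $\frac1k\Lambda_0$ for some $k$. Put $m=|G_U/R|$ and $\Lambda=\frac1{km}\Lambda_0$.

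Let $E_U=V_U\otimes\R$, with the Delaunay decomposition determined by $\Lambda$, rescaled by the factor $km$. The vertex set is $\Lambda$, and $G_U$ acts by cellular isometries. In the monomial case the cells are unit cubes.

By (c), the stabiliser in $G_U$ of a component $D$ of $Y\sm Y_U$ acts on $E_U$ through a group of order dividing $m$. So it fixes the barycentre of the orbit of $0$, which is a point of $\Lambda$. Making such a choice for one component in each $G_U$-orbit, we obtain a $G_U$-equivariant locally constant map
\[\rho_U\colon Y\sm Y_U\to\Lambda.\]

We do this for one block in each of the finitely many $G$-orbits, and transport the data by $G$ to the others. Conditions (a) and (b) then hold for all blocks. Let $X$ be the resulting blow-up of $Y$. It is CAT(0) by Proposition~\ref{blow-up}, and it is a cube complex in the monomial case. The group $G$ acts on $X$ by cellular isometries, and the projection $X\to Y$ is equivariant.

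\subsection{Verifying the properties}

\begin{claim}\label{lattice}
For each cube $c$ of $Y$, the group $A_c$ acts on $E_c$ freely and cocompactly by translations.
\end{claim}
\begin{proof}
We may assume that $A_c=A_\Sigma$, as in Claim~\ref{stabilisers}. The blocks fixing $c$ are the groups $U=A_{Z(v)}$ with $v\in\Sigma$, one for each class $[v]\subseteq\Sigma$. So $E_c$ has a basis indexed by $\Sigma$. The abelian group $A_\Sigma$ normalises each of these blocks, and so acts by translations.

Let $w\in\Sigma$. By (b), it acts trivially on $E_U$ unless $U\leq A_{Z(w)}$. By (a), if $U=A_{Z(w)}$ then it translates $E_U$ by the basis vector $w$. Ordering the blocks compatibly with inclusion, we see that the matrix of translation vectors is unitriangular.
\end{proof}

By Claims~\ref{cocompact} and~\ref{lattice}, the group $A$ acts freely on $X$ with finitely many orbits of cells. Hence $X$ is locally finite, and the action of $G$ is proper and cocompact.

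For each cube $c$, the group $A_c$ lies in the stabilisers of the walls crossing $c$. So Claims~\ref{dimension} and~\ref{lattice} give
\[\dim(c\times E_c)=\dim c+\operatorname{rank}A_c\leq\dim\Gamma.\]
Conversely $\dim X\geq\dim\Gamma$, because $\Z^{\dim\Gamma}$ acts freely on the contractible complex $X$. This proves Theorem~\ref{main}. \qed

\section{Necessity of the hypotheses}

\subsection{The centre}
The obstruction in $H^3(H;Z(A))$ is known to defeat Nielsen realisation for some nilmanifolds \cite{RS} and Seifert fibred spaces \cite{ZZ}. It does so for RAAGs as well.

\begin{prop}\label{example}
Some subgroup of order two in $\Out(F_3\times\Z)$ is not induced by an extension, and hence is not realised.
\end{prop}
\begin{proof}
Let $a,b,c$ be a basis of $F_3$, and let $z$ generate $\Z$. Define an automorphism $\alpha$ by
\[a\mapsto az,\qquad b\mapsto c,\qquad c\mapsto aba^{-1},\qquad z\mapsto z^{-1}.\]
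Then $\alpha^2$ is conjugation by $a$, so the outer class of $\alpha$ has order two. An extension would contain an element $\tau$ acting as $\alpha$, with $\tau^2\in F_3\times\Z$. Then $\tau^2=az^k$ for some $k$. Since $\tau$ commutes with $\tau^2$, we get $az^k=\alpha(az^k)=az^{1-k}$, which is impossible.
\end{proof}

The failure can always be repaired by enlarging the finite group.

\begin{prop}
For every $\phi\colon H\to\Out(A)$ with $H$ finite, there is an epimorphism $\widetilde H\to H$ with finite abelian kernel such that $\widetilde H\to\Out(A)$ is realised on a compact NPC piecewise Euclidean complex of dimension $\dim\Gamma$.
\end{prop}
\begin{proof}
Let $n=|H|$. Let $\widehat A$ be obtained from $A$ by enlarging the centre $Z$, which is a direct factor, to $\frac1nZ$. Automorphisms of $A$ extend canonically to $\widehat A$, so $\phi$ gives an outer action on $\widehat A$. Its obstruction is the image of that of $\phi$ under $H^3(H;Z)\to H^3(H;\frac1nZ)$. This map can be identified with multiplication by $n$, so it is zero. We thus get an extension $G$ of $\widehat A$ by $H$, in which $A$ is normal. Apply Theorem~\ref{main} and take $\widetilde H=G/A$.
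\end{proof}

\subsection{Cube complexes}
For $A=\Z^n$, the next result is part of Hagen's characterisation of cocompactly cubulated crystallographic groups \cite{Hag}.

\begin{prop}\label{converse}
Let $G$ contain $A$ as a normal subgroup of finite index. If $G$ acts properly and cocompactly on a CAT(0) cube complex, then $G/A\to\Out(A)$ is monomial.
\end{prop}
\begin{proof}
An abelian subgroup is \emph{highest} if no finite index subgroup of it lies in a virtually abelian subgroup of larger rank. If $\Sigma$ is a maximal clique, then $A_\Sigma$ is highest in $A$, since it is the centraliser of each of its finite index subgroups.

We use the following results of Wise--Woodhouse \cite[Theorem 3.6, Lemma 4.2, and Theorem 4.1 with its proof]{WW}. The group $A_\Sigma$ acts cocompactly on a convex subcomplex $C_1\times\dots\times C_p$, where $p=|\Sigma|$ and each $C_i$ is quasi-isometric to a line. A finite index subgroup of $A_\Sigma$ has a basis $a_1,\dots,a_p$ such that $a_i$ moves only the $i$-th coordinate. The intersection of $A_\Sigma$ with any other highest abelian subgroup is commensurable with the subgroup generated by some of the $a_i$.

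Let $U=A_{Z(v)}$ be a block, and take $\Sigma\ni v$. For each $w\in Z(v)$, the clique $Z(w)\subseteq\Sigma$ is the intersection of the maximal cliques containing $w$. Hence $U\otimes\Q$ and $U^+\otimes\Q$ are each spanned by some of the $a_i$.

The stable translation length $\ell$ for the combinatorial metric is invariant under conjugation in $G$, and satisfies
\[\ell(a_1^{n_1}\cdots a_p^{n_p})=\sum_i|n_i|\,\ell(a_i).\]
So $N_G(U)$ preserves a weighted $\ell^1$-norm on $U\otimes\R$, and therefore permutes its coordinate axes. The axes outside $U^+\otimes\R$ give an invariant decomposition of $V_U$ into lines. As $N_G(U)$ acts through a finite group, it permutes suitable generators of these lines up to sign.
\end{proof}

\end{document}
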